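# Sequentially Tested Square Surrogates and Nearly Exponential Lower Bounds for Semidefinite Relaxations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every semidefinite programming (SDP) relaxation that beats the ratio 1/2 for Max-3XOR, or 7/8 for Max-3SAT, by a constant has size $\exp(\Omega(n/\log^2 n))$ on $n$ variables. The exponent is optimal up to the logarithms, and the best earlier bound known to us is quasi-polynomial. For Max-3XOR the bound also holds on random instances. The main tool is a dimension-free approximation theorem: after a fixed amount of Gaussian noise, any bounded positive semidefinite matrix function is within $e^{-s}$, up to a factor of its matrix size, of a sum of squares of degree $O(s\log^2 s)$. The proof resembles the surrogate-and-acceptance scheme of Zhang, Liu, and Zhao. We also show that low-degree indistinguishability makes noisy pseudo-calibration feasible for every small SDP relaxation, and we give an explicit linear matroid whose polytope no small SDP approximates within $n^{1/4-\varepsilon}$.

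**Keywords:** semidefinite programming, extended formulation, constraint satisfaction, sum of squares, surrogate function

## 1. Introduction

Many combinatorial problems are approached by embedding their solutions in a convex set and optimizing a linear objective over it. A set $\mathcal K\subseteq\mathbb R^m$ has an *SDP description of size $r$* if

$$\mathcal K=\{\pi(Z): Z\in\mathcal A,\ Z\succeq 0\},\tag{1}$$

where $\mathcal A$ is an affine space of symmetric $r\times r$ matrices and $\pi$ is affine. Linear programs (LPs) with $r$ inequalities are the diagonal case. The coefficients are arbitrary, so a lower bound on $r$ applies to every formulation and needs no complexity assumption.

### 1.1. Problem setting

A Max-3XOR instance consists of triples $H=(e_1,\dots,e_m)$ from $[n]$ and signs $b\in\{\pm1\}^m$. For $z\in\{\pm1\}^n$, put $y_j(z)=\prod_{i\in e_j}z_i$. A *relaxation* is a set $\mathcal K$ of the form (1) containing every $y(z)$. It may depend on $H$ in any way, but not on $b$. The exact and relaxed fractions of satisfied constraints are

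$$\mathrm{opt}(b)=\frac12+\max_z\frac{\langle b,y(z)\rangle}{2m},\qquad \mathrm{sdp}(b)=\frac12+\sup_{y\in\mathcal K}\frac{\langle b,y\rangle}{2m}.$$

The cube $[-1,1]^m$ gives the ratio 1/2, and size $2^n$ gives an exact formulation. This paper addresses the following question: *can an SDP relaxation of subexponential size, say $\exp(n^{0.99})$, do substantially better than the cube?* We show that it cannot.

Our method resembles the enhanced stochastic majorization-minimization algorithm of Zhang, Liu, and Zhao (2023). That algorithm proposes a cheap one-sided surrogate, which may be a poor one. It checks the proposal on random samples whose size grows over the run, and a rejected proposal costs only time. Our setting is a problem in analysis. Our surrogate is a square lying below a matrix function, the samples measure its degree, and rejected parts return to the iterate. As in their piecewise affine approximation bound, it is essential that the surrogate has a Lipschitz modulus independent of the target accuracy. We use none of their theorems.

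### 1.2. Literature review

Yannakakis (1991) initiated the study of formulation size. For exact LP formulations, Fiorini et al. (2015) proved an exponential bound for the correlation polytope. For approximate constraint satisfaction, Chan et al. (2016) obtained quasi-polynomial LP bounds, which Kothari et al. (2017) raised to $\exp(n^c)$ for a small $c>0$. Brown-Cohen and Raghavendra (2020) obtained $\exp(n^{1/3-o(1)})$ for LPs that refute random instances with linearly many three-variable constraints.

Less is known for SDPs. Grigoriev (2001) and Schoenebeck (2008) proved linear degree bounds for the sum-of-squares hierarchy. Lee et al. (2015) transferred degree bounds to arbitrary SDPs by approximating matrix functions with low-degree squares. They obtained $n^{\Omega(\log n/\log\log n)}$ for approximating constraint satisfaction problems and $\exp(\Omega(n^{2/13}))$ for the correlation polytope. Theirs is the closest earlier work, and we share its aim of approximation by squares. Their argument plants a small hard instance among many more variables. An exponentially small approximation error lets us avoid that loss.

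Barak et al. (2019) introduced pseudo-calibration, which builds a candidate SDP solution from the low-degree moments of a planted distribution. Hopkins et al. (2017) related it by duality to low-degree matrix polynomials, a duality we also use. They and Raghavendra et al. (2018) conjectured that low-degree indistinguishability implies sum-of-squares lower bounds for noise-robust problems. The positivity proofs known to us are specific to particular models.

Rothvoß (2013) showed by counting that some matroid polytopes require exponential LPs. Finding an explicit example has remained open; see Göös et al. (2018). Cavalar et al. (2025) gave an explicit matroid that is hard for monotone circuits.

### 1.3. Contributions

1. *Approximation aspect.* Theorem 1 approximates smoothed positive semidefinite matrix functions by sums of squares, with degree nearly linear in the logarithm of the inverse error.

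2. *Feasibility aspect.* Theorem 2 proves a version of the pseudo-calibration conjecture. It covers Gaussian null distributions and all SDP relaxations whose feasible region does not depend on the instance.

3. *Complexity aspect.* Theorem 3 and Corollary 2 answer the question of Section 1.1, and determine the SDP size of the correlation polytope up to logarithms in the exponent. Theorem 4 gives an explicit hard matroid.

Section 2 develops the approximation result, Section 3 derives the lower bounds, and Section 4 concludes. The appendices contain all proofs.

## 2. Approximation of Smoothed Matrix Functions by Squares

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$, with orthonormal Hermite basis $(h_\alpha)$. The noise operator is

$$T_\rho f(x)=\mathbb E_{y\sim\gamma}f\big(\rho x+\sqrt{1-\rho^2}\,y\big),\qquad T_\rho h_\alpha=\rho^{|\alpha|}h_\alpha .$$

Write $P_t=T_{e^{-t}}$. Operators act entrywise on matrices, and $\|F\|_p$ is the $L^p(\gamma)$ norm of the Frobenius norm $\|F(x)\|_{\mathrm F}$. We call a measurable symmetric $r\times r$ matrix function $A$ *admissible* if $0\preceq A\preceq I$.

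### 2.1. Factors and a one-sided surrogate

The *mass* of $A\succeq0$ is $v(A)=r^{-1}\mathbb E_\gamma\operatorname{tr}A$. A *factor* of $A$ is a countable family $G=(G_\iota)$ of $r\times r$ matrix functions with $G^\top G:=\sum_\iota G_\iota^\top G_\iota=A$ almost everywhere. Its *degree profile* is

$$\mu_G(N)=\frac1r\sum_\iota\sum_{|\alpha|=N}\|\widehat G_\iota(\alpha)\|_{\mathrm F}^2,\qquad N=0,1,\dots$$

This is a measure of total mass $v(A)$. We seek a factor with little mass at high degrees.

Noise allows us to sample the degree of a factor. Define

$$B_{t,\alpha}G(x)=\mathbb E_{y\sim\gamma}\big[G\big(e^{-t}x+\sqrt{1-e^{-2t}}\,y\big)h_\alpha(y)\big],\qquad B_{t,j}G=(B_{t,\alpha}G)_{|\alpha|=j}.$$

**Lemma 1 (Degree sampling).** *We have $P_t(G^\top G)=\sum_{j\ge0}(B_{t,j}G)^\top B_{t,j}G$, and for $N\ge j$,*

$$\mu_{B_{t,j}G}(N-j)=\mu_G(N)\,\mathbb P\big[\mathrm{Bin}(N,1-e^{-2t})=j\big].$$

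This classical identity describes photon loss in quantum optics. A component of degree $N$ behaves like $N$ particles with independent exponential lifetimes of rate 2, and $j$ counts the deaths.

**Lemma 2 (Square surrogate).** *Let $\kappa=1/250$ and $\psi(\lambda)=(\sqrt\lambda-\kappa)_+$. For admissible $A$ and $u>0$, put $G=\psi(P_uA)$ and $R_0=P_uA-G^2$, where $\psi$ acts on eigenvalues. Then*

$$0\preceq R_0\preceq2\kappa I,\qquad \sum_N N\mu_G(N)\le\frac{v(A)}{16\kappa^2u}.$$

The square root itself is not Lipschitz. Clipping it at a fixed level gives a fixed modulus and leaves a nonnegative remainder. Such truncations are familiar from Sobolev inequalities (Bakry et al. 1995).

### 2.2. Sequential acceptance scheme

Lemma 2 controls only the mean degree. To get an exponentially small tail, we test the surrogate on growing samples, in the manner of a sequential test (Wald 1945). Put $C_0=10^9$, $t_0=0$, and for $i\ge1$,

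$$t_i=2^iu,\qquad p_i=1-e^{-2t_i},\qquad D_i=C_0i^2/u.$$

> **Algorithm 1** (one round, with $L$ tests).
> 1. Form $G$ and $R_0$ by Lemma 2. Start with the single branch $G$.
> 2. For $i=1,\dots,L$, split every surviving branch by the operators $B_{t_i-t_{i-1},j}$, $j\ge0$. Let $J_i$ be the sum of the indices $j$ along a branch so far. Reject the branch if $J_i>p_iD_i$.
> 3. Let $R_i$ be the sum of the squares of the branches rejected at test $i$. Let $S_L$ be the corresponding sum over the survivors.

By Lemma 1, for $t\ge u+t_L$,

$$P_tA=\sum_{i=0}^LP_{t-u-t_i}R_i+P_{t-u-t_L}S_L.\tag{2}$$

Each $R_i$ is positive semidefinite, so it can enter a new round. A late rejection wastes much time, but the rising thresholds make its mass exponentially small in the time wasted. This gives the following bound.

**Proposition 1 (Degree tail).** *Let $0<u<1/2$ and $D=C_0u^{-1}\log_2^2(1/u)$. Define $w(A)=\inf\{\mu_G(N>D):G^\top G=A\}$. For admissible $A$ and $0\le t\le1/2$,*

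$$w(P_tA)\le e^{3-t/u}\sqrt{v(A)}.$$

### 2.3. Nonasymptotic approximation bound

To pass to polynomials we need a degree cutoff that behaves well beyond $L^2$. The next lemma follows the conformal mapping method of Eskenazis and Ivanisvili (2020).

**Lemma 3 (Smooth cutoff).** *For $\rho\in(0,1)$ there are $\theta\in(0,1)$ and operators $U_{\rho,k}h_\alpha=c_{k,|\alpha|}h_\alpha$, with real coefficients, $c_{k,0}=1$, and $c_{k,j}=0$ for $j>k$, such that*

$$\|T_\rho F-U_{\rho,k}F\|_p\le\frac{\theta^{k+1}}{1-\theta}\|F\|_p$$

*for all $d$, all $p\in[2,8]$, and all Hilbert-space-valued $F$.*

**Theorem 1 (Approximation by squares).** *For $\rho\in(0,1)$ there are $c>0$ and $k_0$, depending only on $\rho$, with the following property. Let $k\ge k_0$ and*

$$\eta_k=\exp(-ck/\log^2k).$$

*For all $d$, $r$ and admissible $A$, there is a matrix polynomial $S=Q^\top Q$ of degree at most $k$ with $\|T_\rho A-S\|_4\le r\eta_k$.*

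From now on $U=U_{\rho,k}$, and $k_0$ is large enough that the error factor in Lemma 3 is at most $\eta_k$. For a random vector $X\in\mathbb R^d$ with finite moments, the *low-degree advantage* is

$$\mathrm{Adv}_{k}(X)=\sup\{\mathbb Ef(X):\deg f\le k,\ \|f\|_2\le1\}.$$

It is at least 1, with equality when $X$ has the Gaussian moments up to order $k$. Write $\lambda_-(M)=\max\{0,-\lambda_{\min}(M)\}$.

**Corollary 1 (Transfer of positivity).** *For admissible $A$ and $k\ge k_0$,*

$$\mathbb E\,\lambda_-\big((UA)(X)\big)\le2r\eta_k\sqrt{\mathrm{Adv}_{2k}(X)}.$$

The law of $X$ may be singular with respect to $\gamma$.

## 3. Lower Bounds for Semidefinite Relaxations

### 3.1. Feasibility of the pseudo-calibrated rule

Let $(X,Y)$ be a planted pair, where $X\in\mathbb R^d$ is the instance and the solution $Y\in\mathbb R^m$ takes finitely many values. With $\Gamma(x,x')=\sum_\alpha c_{k,|\alpha|}h_\alpha(x)h_\alpha(x')$, the kernel of $U$, define

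$$\ell(x)=\mathbb E\,\Gamma(x,X),\qquad \bar Y(x)=\mathbb E[\Gamma(x,X)Y].$$

The ratio $\bar Y/\ell$ is the pseudo-calibrated decision rule of the noisy planted model, formed with the cutoff of Lemma 3.

**Theorem 2 (Feasibility).** *Let $k\ge k_0$, and let $\mathcal K$ have an SDP description of size $r$ and contain all values of $Y$. There are $y_0\in\mathcal K$ and a measurable $\delta:\mathbb R^d\to(0,\infty)$ with*

$$\mathbb E_\gamma\delta\le3(r+1)^2\eta_k\sqrt{\mathrm{Adv}_{2k}(X)}$$

*such that, for every $x$,*

$$\ell(x)+\delta(x)>0\qquad\text{and}\qquad\frac{\bar Y(x)+\delta(x)y_0}{\ell(x)+\delta(x)}\in\mathcal K.$$

When the advantage is bounded, the correction $\delta$ is negligible for all relaxations of size $\exp(o(k/\log^2k))$. These include sum-of-squares relaxations of that size over a fixed domain.

### 3.2. Constraint satisfaction problems

**Theorem 3 (Random Max-3XOR).** *For $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$ such that the following holds for large $n$. Let $m=\Delta n$ with $1\le\Delta\le\sqrt n/\log^2n$, and draw the triples of $H$ independently and uniformly. With probability $1-O(\Delta/\sqrt n)$ over $H$, every relaxation of size*

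$$r\le\exp\Big(\frac{c_\varepsilon n}{\Delta^2\log^2n}\Big)$$

*satisfies $\mathrm{sdp}(b)>1-\varepsilon$ for all but a fraction $e^{-\varepsilon^2m/2}$ of the signs $b$.*

The true optimum is at most $1/2+\Delta^{-1/2}$ with high probability. The exponent $n/\Delta^2$ matches the refutation algorithm of Raghavendra et al. (2017) up to logarithms.

For the next statement, a relaxation of a constraint satisfaction problem is understood as in Lee et al. (2015). Each assignment has a feasible matrix, and each instance has an affine objective that is correct at these matrices.

**Corollary 2.** *(a) For fixed $\varepsilon>0$, an SDP relaxation with ratio $1/2+\varepsilon$ for Max-3XOR, or $7/8+\varepsilon$ for Max-3SAT, has size $\exp(\Omega(n/\log^2n))$.*

*(b) Every SDP description of the correlation polytope $\operatorname{conv}\{aa^\top:a\in\{0,1\}^n\}$ has size $\exp(\Omega(n/\log^2n))$.*

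### 3.3. An explicit matroid

Let $q$ be a power of 2, $n=q^2$, and $h=\lceil\sqrt q\rceil$. Represent $(t,a)\in\mathbb F_q^2$ by the vector $(t^ia^j)_{0\le i,j<h}$. Let $\mathcal P_q\subseteq\mathbb R^n$ be the independent set polytope of this linear matroid.

**Theorem 4.** *Fix $\varepsilon\in(0,1/4)$. If $\mathcal P_q\subseteq\mathcal K\subseteq n^{1/4-\varepsilon}\mathcal P_q$, then every SDP description of $\mathcal K$ has size $\exp(\Omega(n^{\varepsilon/2}/\log^2n))$.*

The vectors come from the interpolation step of Sudan (1997). The graph of a random function has nearly full rank, whereas the graph of a random low-degree polynomial has small rank and the same low-order marginals. Dughmi et al. (2024) used low-rank sets with limited independence in a different setting.

### 3.4. Comparison with existing bounds

Table 1 lists the earlier bounds known to us. For exact LP formulations of the correlation polytope, the bound $2^{\Omega(n)}$ of Fiorini et al. (2015) remains stronger than ours.

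**Table 1.** Lower bounds on formulation size.

| Problem | Earlier LP bound | Earlier SDP bound | This paper (LP and SDP) |
|---|---|---|---|
| Max-3XOR and Max-3SAT, nontrivial ratio | $\exp(n^c)$ | $n^{\Omega(\log n/\log\log n)}$ | $\exp(\Omega(n/\log^2n))$ |
| Random 3XOR, $m=O(n)$ | $\exp(n^{1/3-o(1)})$ | hierarchies only | $\exp(\Omega(n/\log^2n))$ |
| Correlation polytope | $2^{\Omega(n)}$ | $\exp(\Omega(n^{2/13}))$ | $\exp(\Omega(n/\log^2n))$ |
| Explicit matroid polytope | no superpolynomial bound | no superpolynomial bound | $\exp(n^{\Omega(1)})$ |

## 4. Conclusion

Sequential testing turns a square surrogate with constant error into an approximation with exponentially small error. This yields nearly exponential lower bounds for general SDP relaxations. Two limitations remain. We do not know whether the factor $\log^2k$, which comes from the rising thresholds, can be removed. Also, Theorem 2 needs positive noise and does not impose instance-dependent constraints exactly, so it does not give lower bounds with perfect completeness.

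## Appendix A. Proofs of the Results in Section 2

For a matrix or a family of matrices, write $|G|^2=r^{-1}\sum_\iota\|G_\iota\|_{\mathrm F}^2$.

### A.1. Proof of Lemma 1

The first identity is Parseval's formula in the variable $y$. The Hermite addition formula gives

$$B_{t,\alpha}h_\beta=\binom{\beta}{\alpha}^{1/2}e^{-t|\beta-\alpha|}(1-e^{-2t})^{|\alpha|/2}h_{\beta-\alpha}\tag{3}$$

for $\alpha\le\beta$, and zero otherwise. For fixed $\alpha$, distinct $\beta$ have orthogonal images. Square the coefficients and use $\sum_{|\alpha|=j}\binom\beta\alpha=\binom{|\beta|}j$. ∎

### A.2. Proof of Lemma 2

On $[0,1]$ we have $0\le\lambda-\psi(\lambda)^2\le2\kappa$, which proves the first claim.

The function $\psi$ is $(2\kappa)^{-1}$-Lipschitz. For positive semidefinite $M,M'$ with orthonormal eigenpairs $(\lambda_i,\xi_i)$ and $(\lambda'_j,\xi'_j)$,

$$\|\psi(M)-\psi(M')\|_{\mathrm F}^2=\sum_{i,j}\big(\psi(\lambda_i)-\psi(\lambda_j')\big)^2\langle\xi_i,\xi_j'\rangle^2\le\frac{\|M-M'\|_{\mathrm F}^2}{4\kappa^2}.$$

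If $x,x'$ are standard Gaussian vectors with correlation $e^{-t}$, then every square-integrable $F$ satisfies

$$\mathbb E|F(x)-F(x')|^2=2\sum_N(1-e^{-tN})\mu_F(N).$$

Apply this to $G$ and to $P_uA$, divide by $2t$, and let $t\downarrow0$. Monotone convergence gives

$$\sum_NN\mu_G(N)\le\frac1{4\kappa^2}\sum_NNe^{-2uN}\mu_A(N)\le\frac{\mathbb E|A|^2}{16\kappa^2u},$$

where $\mu_A$ is the profile of the one-member family $(A)$. Finally, $\mathbb E|A|^2\le v(A)$ because $A^2\preceq A$. ∎

### A.3. Proof of Proposition 1

The functional $w$ is positively homogeneous and satisfies $w\le v$. It is subadditive, by concatenation of factors. Lemma 1 gives $w(P_tA)\le w(A)$. Define

$$\Phi(t)=\sup\big\{w(P_tA)/\sqrt{v(A)}: A\text{ admissible},\ v(A)>0\big\}.$$

Then $\Phi\le1$. By homogeneity, whenever $0\preceq R\preceq aI$,

$$w(P_tR)\le\Phi(t)\sqrt{a\,v(R)}.\tag{4}$$

We prove $\Phi(t)\le e^{3-t/u}$ by induction on $\lceil t/u\rceil$. It is trivial for $t\le3u$. For $3u<t\le1/2$, run Algorithm 1 with the largest $L\ge1$ such that $u+t_L\le t$. Then

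$$t/u<1+2^{L+1},\qquad D\ge D_{L+1},\qquad p_i\ge2^iu\quad(1\le i\le L).$$

The last two inequalities use $t_L\le1/2$.

*Distribution of the tests.* By repeated use of Lemma 1, the mass of any set of branches is computed as follows. Draw $N$ according to $\mu_G$, whose total mass is at most $v(A)$, and let $J_i$ count the deaths by time $t_i$ among $N$ particles. Thus $J_i\sim\mathrm{Bin}(N,p_i)$, and the remaining degree is $N-J_i$.

For a binomial variable with mean $\mu$, Chernoff's bound for the tail beyond $a$, on either side of $\mu$, is

$$\exp\big(-a\log(a/\mu)+a-\mu\big)\le\exp\big(-(\sqrt a-\sqrt\mu)^2\big).$$

Hence failing test $i$ when $N\le D_i$, or passing it when $N\ge D_i$, has probability at most

$$\exp\big(-2^iu(\sqrt N-\sqrt{D_i})^2\big).\tag{5}$$

*Rejected branches.* Put $\bar D_i=C_0(i-\tfrac12)^2/u$. For $i\ge2$, rejection at test $i$ requires passing test $i-1$ and failing test $i$. Apply (5) to the first event if $N\ge\bar D_i$, and to the second otherwise. This gives

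$$v(R_i)\le\beta_iv(A),\qquad\beta_i=e^{-C_02^{i-3}}.$$

For $i=1$, Lemma 2 and Markov's inequality bound the mass of $\{N\ge\bar D_1\}$ by $v(A)/(4\kappa^2C_0)$. For smaller $N$, (5) is at most $e^{-C_0/2}$. So $v(R_1)\le\beta_1v(A)$ with $\beta_1=2\cdot10^{-5}$.

Moreover, $R_i\preceq P_{t_i}(G^2)\preceq I$ for $i\ge1$, while $R_0\preceq2\kappa I$ and $v(R_0)\le v(A)$.

*Surviving branches.* A survivor of degree above $D$ has $N>D\ge D_{L+1}$ and has passed test $L$. By (5),

$$w(S_L)\le e^{-C_02^L}v(A).$$

*Recursion.* Combining these bounds with (2) and (4) gives

$$\Phi(t)\le\sqrt{2\kappa}\,\Phi(t-u)+\sum_{i=1}^L\sqrt{\beta_i}\,\Phi(t-u-2^iu)+e^{-C_02^L}.$$

By the induction hypothesis,

$$\frac{\Phi(t)}{e^{3-t/u}}\le e\sqrt{2\kappa}+e^3\sqrt{\beta_1}+\sum_{i\ge2}e^{1+2^i-C_02^{i-4}}+e^{(2-C_0)2^L}.$$

Each of the four terms is less than 1/4. ∎

### A.4. Proof of Lemma 3

We use complex hypercontractivity (Weissler 1979, Epperson 1989): in every dimension, the operator $T_zh_\alpha=z^{|\alpha|}h_\alpha$ is a contraction on complex $L^8(\gamma)$ for $z$ in the lens

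$$\Omega=\{z\in\mathbb C:|z-3\mathrm i/\sqrt7|<4/\sqrt7,\ |z+3\mathrm i/\sqrt7|<4/\sqrt7\}.$$

The lens lies in the unit disc and contains $(-1,1)$. So $T_z$ is also a contraction on $L^2$ and, by interpolation, on $L^p$ for $2\le p\le8$.

Let $\varphi$ map the unit disc conformally onto $\Omega$, with $\varphi(0)=0$ and $\varphi'(0)>0$. By symmetry its Taylor coefficients are real, and $\theta=\varphi^{-1}(\rho)\in(0,1)$. On polynomials, expand $T_{\varphi(\zeta)}=\sum_j\zeta^jW_j$. Cauchy's estimate gives $\|W_j\|_{p\to p}\le1$. The operator $W_j$ multiplies $h_\alpha$ by the $j$th coefficient of $\varphi^{|\alpha|}$, which vanishes when $|\alpha|>j$.

Thus $U_{\rho,k}=\sum_{j\le k}\theta^jW_j$ has the stated properties on polynomials, and by density on $L^p$. A bounded operator on real $L^p$ has the same norm on Hilbert-space-valued $L^p$, by the Marcinkiewicz–Zygmund theorem. ∎

### A.5. Proofs of Theorem 1 and Corollary 1

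*Proof of Theorem 1.* Let $s\ge2$, $\sigma=\rho^{1/3}$, and $\tau=\log(1/\sigma)$. Apply Proposition 1 with $t=\min\{\tau,1/2\}$ and $u=t/(4s+7)$. Since $w(T_\sigma A)\le w(P_tA)\le e^{-4s-4}$, the function $T_\sigma A$ has a factor $G$ with

$$\mu_G(N>D)\le e^{-4s}/16,\qquad D=O_\rho(s\log^2s).$$

Put $G'=(B_{2\tau,j}G)_{j\le D}$. By Lemma 1,

$$T_\rho A=G'^\top G'+R,\qquad0\preceq R\preceq I,\qquad v(R)\le e^{-4s}/16,\qquad |G'|\le1.$$

As $|R|^4\le r^{-1}\operatorname{tr}R$, we get $\|R\|_4\le\sqrt r\,e^{-s}/2$.

Formula (3) gives $B_{2\tau,\alpha}=(1+\sigma^2)^{|\alpha|/2}T_\sigma B_{\tau,\alpha}$. Therefore $G'=T_\sigma F$, where

$$F=\big((1+\sigma^2)^{|\alpha|/2}B_{\tau,\alpha}G\big)_{|\alpha|\le D},\qquad |F|^2\le2^Dr^{-1}\operatorname{tr}P_\tau(G^\top G)\le2^D.$$

By Lemma 3 there is $k'=O_\rho(D+s)$ such that $Q=U_{\sigma,k'}F$ satisfies $(\mathbb E|G'-Q|^8)^{1/8}\le e^{-s}/6$. Pointwise,

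$$\|G'^\top G'-Q^\top Q\|_{\mathrm F}\le r\big(2|G'-Q|+|G'-Q|^2\big).$$

Hence $\|T_\rho A-Q^\top Q\|_4\le re^{-s}$.

The members of $Q$ lie in a finite-dimensional space of polynomials and have square-summable norms. So $S=Q^\top Q$ is an everywhere positive semidefinite polynomial of degree at most $2k'\le C_\rho s\log^2s$. Take $s=ck/\log^2k$ with $c=\min\{1,1/C_\rho\}$ and $k$ large. ∎

*Proof of Corollary 1.* The polynomial $F=UA-S$ has degree at most $k$, and $\|F\|_4\le2r\eta_k$. Since $S\succeq0$ everywhere, $\lambda_-(UA)\le\|F\|_{\mathrm F}$. The scalar polynomial $\|F\|_{\mathrm F}^2$ has degree at most $2k$, so

$$\mathbb E\|F(X)\|_{\mathrm F}^2\le\mathrm{Adv}_{2k}(X)\,\|F\|_4^2.$$

Apply the Cauchy–Schwarz inequality. ∎

## Appendix B. Proofs of the Results in Section 3

### B.1. Proof of Theorem 2

We first normalize the description. The lemma is a variant of the rescaling of Briët et al. (2015).

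**Lemma 4.** *Let $\mathcal K$ have an SDP description of size $r$, and let $\mathcal Y\subseteq\mathcal K$ be finite. There are $r'\le r+1$, positive semidefinite $r'\times r'$ matrices $(M_y)_{y\in\mathcal Y}$ with $\operatorname{tr}M_y\le r'$, and $y_0\in\operatorname{conv}\mathcal Y$ with the following property. For all real $(a_y)$ and all $\delta>\lambda_-(\sum a_yM_y)$,*

$$\sum a_y+\delta>0,\qquad\frac{\sum a_yy+\delta y_0}{\sum a_y+\delta}\in\mathcal K.$$

*Proof.* Choose feasible $Z_y$ with $\pi(Z_y)=y$, and put $Z_y'=Z_y\oplus(1)$. Let $V$ be the sum of their ranges and $r'=\dim V$. Among convex combinations, let $\bar Z=\sum\omega_yZ_y'$ maximize the determinant on $V$. It is positive definite on $V$. Set $M_y=\bar Z^{-1/2}Z_y'\bar Z^{-1/2}$ on $V$, and $y_0=\sum\omega_yy$. First-order optimality of $\log\det$ gives $\operatorname{tr}M_y\le r'$.

If $\sum a_yM_y+\delta I\succ0$, then $\sum(a_y+\delta\omega_y)Z_y'$ is positive definite on $V$ and zero on $V^\perp$. Its last diagonal entry is $\sum a_y+\delta$. This entry is positive because the last basis vector is not in $V^\perp$. Dividing the upper block by it gives a positive semidefinite affine combination of the $Z_y$. Apply $\pi$. ∎

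Apply Lemma 4 to the values of $Y$, and put $\Lambda(x)=\mathbb E[\Gamma(x,X)M_Y]$. Let $A(x)$ be the orthogonal projection onto the negative eigenspace of $\Lambda(x)$. It is admissible, so Corollary 1 gives

$$\begin{aligned}\mathbb E_\gamma\lambda_-(\Lambda)&\le-\mathbb E_\gamma\operatorname{tr}(A\Lambda)=-\mathbb E\operatorname{tr}\big((UA)(X)M_Y\big)\\&\le r'\,\mathbb E\lambda_-\big((UA)(X)\big)\le2r'^2\eta_k\sqrt{\mathrm{Adv}_{2k}(X)}.\end{aligned}$$

Take $\delta=\lambda_-(\Lambda)+\eta_k$, and use Lemma 4 with $a_y=\mathbb E[\Gamma(x,X)\mathbf 1\{Y=y\}]$. ∎

### B.2. Proof of Theorem 3

Let $k=\lfloor n/(2(46\Delta)^2)\rfloor$. If $j$ triples cover every variable an even number of times, they lie in a set of $\lfloor3j/2\rfloor$ variables. For $j\le2k$, the probability that some $j$ triples of $H$ do so is at most

$$\binom mj\binom n{\lfloor3j/2\rfloor}\Big(\frac{3j}{2n}\Big)^{3j}\le\big(23\Delta\sqrt{j/n}\big)^j\le23\Delta\sqrt{j/n}\;2^{1-j}.$$

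The sum over $1\le j\le2k$ is $O(\Delta/\sqrt n)$. Fix $H$ with no such set of triples. For uniform $z$, any $2k$ coordinates of $Y=y(z)$ are then independent uniform signs.

Put $X_j=Y_j|g_j|$, with independent standard Gaussians $g_j$. Any $2k$ coordinates of $X\in\mathbb R^m$ are independent standard Gaussians. Hence $\mathrm{Adv}_{2k}(X)=1$ and $\ell\equiv1$.

Replace $\mathcal K$ by $\mathcal K\cap[-1,1]^m$. This raises the size to at most $r+2m$ and does not increase $\mathrm{sdp}$. Put $V(b)=m^{-1}\sup_{y\in\mathcal K}\langle b,y\rangle\in[-1,1]$. Theorem 2 gives, for $b=\operatorname{sign}(x)$,

$$m^{-1}\langle b,\bar Y(x)\rangle\le V(b)+2\delta(x).$$

Each $X_j$ is standard Gaussian with sign $Y_j$. By Sheppard's formula and Lemma 3,

$$\mathbb E_\gamma[\operatorname{sign}(x_j)\bar Y_j(x)]=\mathbb E[(U\operatorname{sign})(X_j)\operatorname{sign}(X_j)]\ge\tfrac2\pi\arcsin\rho-\eta_k.$$

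Choose $\rho$ with $\frac2\pi\arcsin\rho=1-\varepsilon/2$. Then

$$\mathbb E_bV(b)\ge1-\varepsilon/2-7(r+2m+1)^2\eta_k.$$

We have $k/\log^2k=\Omega(n/(\Delta^2\log^2n))=\Omega(\log^2n)$. So the right side is at least $1-\varepsilon$ for small $c_\varepsilon$ and large $n$.

Changing one sign changes $V$ by at most $2/m$. McDiarmid's inequality gives $\mathbb P[V\le1-2\varepsilon]\le e^{-\varepsilon^2m/2}$, and $\mathrm{sdp}\ge(1+V)/2$. ∎

### B.3. Proof of Corollary 2

By Hoeffding's inequality and a union bound, $\mathrm{opt}(b)\le1/2+\Delta^{-1/2}$ except with probability $2^ne^{-2n}$.

(a) Let $Z_z$ be the matrix assigned to $z$. Restrict the feasible region to the affine hull of these matrices, which can only lower the relaxed values. For fixed $H$, let $f_b$ be the objective of the instance $b$. Take $b,b'$ differing only in $b_j=1$, $b_j'=-1$, and put $\pi_j=m(f_b-f_{b'})$. Then $\pi(Z_z)=y(z)$, and on the affine hull every objective equals $\frac12+\langle b,\pi\rangle/(2m)$. Theorem 3 therefore applies. With a large constant $\Delta$ and a small error parameter, it gives instances whose ratio $\mathrm{opt}/\mathrm{sdp}$ is below $1/2+\varepsilon$.

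For Max-3SAT, replace each parity constraint by its four clauses. An assignment of value $f$ now has value $3/4+f/4$, so the gap between 1/2 and 1 becomes a gap between 7/8 and 1.

(b) Take $\Delta=16$ and $\varepsilon=1/8$. By Theorem 3, for some $H$ the polytope $\operatorname{conv}\{y(z)\}$ requires size $\exp(\Omega(n/\log^2n))$.

Write $z_i=1-2a_i$, and add a binary variable $a_e$ for each triple $e=\{i,j,l\}$. On binary points,

$$a_ia_j-2a_ia_e-2a_ja_e+3a_e\ge0,$$

with equality exactly when $a_e=a_ia_j$. Imposing all these equalities defines a face of the correlation polytope on $17n$ variables. On this face each $y_j(z)$ is affine in the entries of $aa^\top$. Taking faces and affine images does not increase the size of a description, and the correlation polytope on more variables projects onto this one. ∎

### B.4. Proof of Theorem 4

*Random graphs have nearly full rank.* Consider the $q$ rows $(t^ia_t^j)_{i,j<h}$, $t\in\mathbb F_q$, with indeterminates $a_t$. They are linearly independent. Indeed, split $\mathbb F_q$ into at most $h$ groups of size at most $h$, and give $a_t$ one value on each group, with distinct values for distinct groups. Lagrange interpolation in each of the two variables then isolates any of the $q$ points.

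Now substitute uniform values for the $a_t$, one at a time. Each substitution affects one row, so it lowers the rank by at most one. A nonzero minor of largest order has degree less than $h$ in $a_t$, so the rank drops with probability at most $h/q$. The graph of a uniform function thus has expected rank at least $q-h$.

*Polynomial graphs have small rank.* If $\deg f<2k$, each $t^if(t)^j$ has degree less than $2kh$ in $t$. So the graph of $f$ has rank at most $2kh$.

*Gaussian encoding.* Let $q=2^l$ and $x=(x_t)_{t\in\mathbb F_q}$ with $x_t\in\mathbb R^l$. Identify the sign pattern of $x_t$ with an element $a_t\in\mathbb F_q$. Let $\phi_0(x)\in\{0,1\}^n$ indicate the graph of $a$, and let $\phi(x)$ indicate a maximal independent subset of it, chosen by a fixed rule. Then

$$\|\phi-\phi_0\|_2^2\le h.$$

Take $k=\lceil q^\varepsilon\rceil$, and let $f$ be a uniform polynomial of degree less than $2k$. Give the block $X_t$ the sign pattern $f(t)$ and independent Gaussian magnitudes. Any $2k$ blocks are independent standard Gaussian vectors, so $X$ has the Gaussian moments up to order $2k$.

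Choose $\rho$ with $1-\arccos(\rho)/\pi=2^{-\varepsilon/2}$. Under this noise a block keeps its sign pattern with probability $q^{-\varepsilon/2}$. Applying Lemma 3 to each block gives

$$\mathbb E\langle(U\phi_0)(X),\phi_0(X)\rangle\ge q(q^{-\varepsilon/2}-\eta_k).$$

By moment matching, $\mathbb E\|U(\phi-\phi_0)(X)\|^2=\|U(\phi-\phi_0)\|_2^2\le4h$. Hence

$$\mathbb E\langle(U\phi)(X),\phi_0(X)\rangle\ge q^{1-\varepsilon/2}-q\eta_k-2\sqrt{qh}=(1-o(1))\,q^{1-\varepsilon/2}.\tag{6}$$

*The bound.* Suppose that $\mathcal K$ has size $r$ with $3(r+1)^2\eta_k\le1$. Apply Lemma 4 to the vertices of $\mathcal P_q$, and Corollary 1 to $A(x)=M_{\phi(x)}/r'$. The random variable $\delta=r'\lambda_-((UA)(X))+\eta_k$ has mean at most 1.

The coefficients $(U\mathbf 1\{\phi=y\})(X)$ sum to 1 over $y$, so Lemma 4 gives

$$\frac{(U\phi)(X)+\delta y_0}{1+\delta}\in\mathcal K\subseteq q^{1/2-2\varepsilon}\mathcal P_q.$$

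Since $y_0\ge0$, the rank inequality for the graph of $f$ yields

$$\mathbb E\langle(U\phi)(X),\phi_0(X)\rangle\le2\,q^{1/2-2\varepsilon}\cdot2kh=O(q^{1-\varepsilon}).$$

This contradicts (6) for large $q$. Therefore $3(r+1)^2\eta_k>1$, and $k\ge n^{\varepsilon/2}$ gives the claim. ∎
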